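# SHARP MINIMAX ESTIMATION OF A MULTIDIMENSIONAL DIFFUSION FROM LOW-FREQUENCY DATA

Claude

*Autonomous unpublished manuscript*

> A reflected diffusion in a $d$-dimensional domain is recorded $n$ times, with a fixed interval between records. The optimal rate for estimating its diffusivity has been known since 2004 for $d=1$, while for $d\ge2$ the available guarantees lose a derivative. This article finds both the minimax rate and the sharp constant, in every dimension and for every smooth domain. For Sobolev smoothness $s$, the minimax mean integrated squared error is of order $n^{-2s/(2s+d+2)}$. Its constant is governed by the Fisher information that one transition carries about its starting point. It is also shown that (i) the transition operator determines the diffusivity in a bi-Lipschitz manner in the norm of $H^{-1}$; (ii) a blockwise-shrinkage estimator mimics an oracle that knows the diffusivity; (iii) this estimator attains the sharp constant without knowing the smoothness or the radius of the Sobolev class.

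**1. Introduction.** Let $O\subset\mathbb R^d$ be a bounded domain with smooth boundary. Let $(X_t)$ solve
$$dX_t=\nabla f(X_t)\,dt+\sqrt{2f(X_t)}\,dW_t$$
in $O$, with normal reflection at the boundary. We observe $X_0,X_\tau,\dots,X_{n\tau}$ and wish to estimate the diffusivity $f$. The step $\tau>0$ does not shrink with $n$, so quadratic variation is of no use. The invariant law is uniform whatever $f$ is. All information about $f$ therefore lies in the conditional density of an observation given the preceding one.

The univariate problem is well understood as far as rates are concerned. Building on the spectral identification of [11], Gobet, Hoffmann and Reiß [9] showed that the minimax Mean Integrated Squared Error (MISE) for the diffusion coefficient is of order $n^{-2s/(2s+3)}$; see also [14]. Their inversion formula is one-dimensional.

For $d\ge2$, Nickl [13] proved identifiability and consistency on convex domains. His rates for $f$ are logarithmic in general, and polynomial under a hypothesis related to the hot spots conjecture. Alberti, Barnes, Jambhale and Nickl [1] removed that hypothesis. They found the minimax rate for the transition operator, and bounded the $L_1$ error in $f$ by the $H^2\to H^2$ error in the operator. Such estimates cost two derivatives and give an unsquared error of order $n^{-(s-1)/(2s+d+2)}$. To the best of our knowledge, the minimax rate for $f$ has remained open for $d\ge2$, and the sharp constant for every $d$.

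We settle both questions by the method that Efromovich [5] developed for conditional densities in regression. There the domain is cut into cells on which the Fisher information is nearly constant. The Sobolev budget is shared among the cells in inverse proportion to that information, which produces an integral called the coefficient of difficulty. The resulting lower bound is attained by blockwise shrinkage of sample-mean Fourier coefficients. This method has its roots in [6, 10, 15], and blockwise shrinkage for linear inverse problems is studied in [4].

The obstacle in our setting is that the conditional density depends on $f$ nonlinearly and nonlocally. We show that the information about a rapidly oscillating perturbation of $f$ is nevertheless local, and we construct sample means that extract all of it.

Section 2 describes the model and a stability theorem. Section 3 gives the lower bound and Section 4 the estimator. Sections 5 and 6 present its oracle and minimax properties. Section 7 is a discussion, and Section 8 contains the proofs.

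Throughout, $q:=d+2$, $\ell:=\ln n$, and $\|\cdot\|$ is the $L_2$ norm on $O$ or $O^2$. The symbols $C$, $c$, $\lesssim$ and $\asymp$ refer to positive constants that depend neither on $n$ nor on the member of the function class under consideration. For $\xi\ne0$ we write $\omega:=\xi/|\xi|$.

**2. Considered model.** After rescaling, assume that $\bar O\subset(0,1)^d$, and let $V$ be the volume of $O$. A function $v$ supported in $O$ has Fourier coefficients $v_\xi:=\int v(x)e^{-\mathrm i\xi\cdot x}dx$, $\xi\in2\pi\mathbb Z^d$. Set
$$|v|_s^2:=\sum_\xi|\xi|^{2s}|v_\xi|^2,\qquad \|v\|_\sigma^2:=\sum_\xi(1+|\xi|^2)^\sigma|v_\xi|^2 .$$

As in [13], the diffusivity is known near the boundary. Fix a nonempty open set $U$ with $\bar U\subset O$ and with boundary of measure zero. Fix also an integer $s_0>2+d/2$ and numbers $\kappa\in(0,1)$, $R>0$. The parameter set is
$$\mathcal F:=\{f:\ f=1\text{ outside }U,\ \ f\ge\kappa,\ \ |f-1|_{s_0}\le R\}.$$
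We call $f$ *interior* if $\min f>\kappa$ and $|f-1|_{s_0}<R$. We write $\theta:=f-1$.

Let $L_fv:=\nabla\cdot(f\nabla v)$ with Neumann boundary conditions, and let $p_f(x,y)$ be the symmetric kernel of $P_f:=e^{\tau L_f}$. The observations form a Markov chain with transition density $p_f$, started from the uniform law. The Fisher information of one transition about its starting point is the matrix
$$J_f(x):=\int_O\frac{\nabla_xp_f(x,y)\,\nabla_xp_f(x,y)^\top}{p_f(x,y)}\,dy .$$
The directional and the overall coefficients of difficulty are
$$D(f,\omega):=\frac V2\int_U\frac{f^2(x)\,dx}{\omega^\top J_f(x)\,\omega},\qquad D(f):=(2\pi)^{-d}\int_{S^{d-1}}D(f,\omega)\,d\omega .\tag{2.1}$$
Here $d\omega$ is surface measure, or counting measure if $d=1$.

THEOREM 2.1. *For all $f,\tilde f\in\mathcal F$,*
$$c\|f-\tilde f\|_{-1}\le\|P_f-P_{\tilde f}\|_{L_2\to L_2}\le\|p_f-p_{\tilde f}\|\le C\|f-\tilde f\|_{-1}.\tag{2.2}$$
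*Further, $J_f(x)$ is positive definite, uniformly in $f\in\mathcal F$ and in $x$ from any compact subset of $O$. The function $D(f,\omega)$ is continuous on $(\mathcal F,\|\cdot\|_{-1})\times S^{d-1}$ and is bounded away from zero and infinity.*

**3. Sharp local-minimax lower bound.** For real $s>s_0$, $Q>0$ and a pivot $f_0\in\mathcal F$, introduce the class
$$\mathcal S(s,Q,f_0,\rho):=\{f\in\mathcal F:\ |f-f_0|_s^2\le Q,\ \|f-f_0\|_\infty\le\rho\}.$$
Define
$$R_n(f):=P(s)\,Q^{q/(2s+q)}\Big[\frac{D(f)}n\Big]^{2s/(2s+q)},\qquad P(s):=\frac{(2s+q)^{q/(2s+q)}}{q}\Big[\frac s{s+q}\Big]^{2s/(2s+q)}.\tag{3.1}$$

THEOREM 3.1. *Let $f_0$ be interior, $s>s_0$ and $\rho_n\ge1/\ell$. Then*
$$\inf_{\check f}\ \sup_{f\in\mathcal S(s,Q,f_0,\rho_n)}R_n^{-1}(f)\,E_f\|\check f-f\|^2\ge1+o(1).$$
*The infimum is over all estimators, including those that know $f_0$, $s$, $Q$ and $\rho_n$.*

**4. Blockwise-shrinkage estimator.** Let $n$ be large. Split the record into twelve segments separated by gaps of $\lceil\ell^2\rceil$ steps. One pilot segment and ten auxiliary segments have $m:=\lfloor n/\ell\rfloor$ transitions each. The main segment has the remaining $n(1+o(1))$ transitions. Set $C_0:=\sup_{\mathcal F}\|f\|_\infty$.

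*Pilot.* For $u=1,\dots,n$, let $\mathcal T_u$ consist of the real trigonometric polynomials with frequencies $|\xi|\le u$ whose coefficients lie in $n^{-1}(\mathbb Z+\mathrm i\mathbb Z)$ and have modulus at most $C_0+1$. To each $T\in\mathcal T_u$ attach an $f_T\in\mathcal F$ minimizing $\|f_T-1-T\|_{-1}$, and the weight $w_T:=u+\ln\#\mathcal T_u$. The pilot $\tilde f$ is the $f_T$ that maximizes the log-likelihood of the pilot segment minus $2w_T$. This is a minimum-complexity estimator in the sense of [3]. A tilde marks any object computed from $\tilde f$.

*Empirical Fourier coefficients.* Take a smooth $\zeta$ with $0\le\zeta\le1$ that equals one near $\bar U$, vanishes outside the $\ell^{-1}$-neighborhood of $\bar U$, and has $k$th derivatives $O(\ell^k)$. With $\tilde S:=\nabla_x\ln\tilde p$ and $\xi\ne0$, set
$$G_\xi(x,y):=\zeta(x)e^{-\mathrm i\xi\cdot x}\,\frac{\mathrm i\,\xi\cdot\tilde S(x,y)}{\xi^\top\tilde J(x)\,\xi},\qquad\Gamma_\xi:=L_{\tilde f}G_\xi ,\tag{4.1}$$
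where the operator acts on $x$. For a segment $Z_0,\dots,Z_N$ of the observations, define
$$\hat\theta_\xi:=\tilde\theta_\xi+\frac V{2N}\sum_{l=1}^N[\Gamma_\xi(Z_{l-1},Z_l)+\Gamma_\xi(Z_l,Z_{l-1})]-\int_{O^2}\tilde p\,\Gamma_\xi ,\tag{4.2}$$
and put $\hat\theta_0:=\tilde\theta_0$. The notation $\hat\theta_\xi$ refers to the main segment, and $\hat\theta_\xi^{(1)},\dots,\hat\theta_\xi^{(10)}$ to the auxiliary ones.

*Shrinkage.* Set $r_k:=\ell^3(1+1/\ell)^{k-1}$. The blocks are $B_0:=\{|\xi|<r_1\}$ and $B_k:=\{r_k\le|\xi|<r_{k+1}\}$ for those $k\ge1$ with $r_k\le n$. For $k\ge1$, let $\hat\Theta_k$ be the median of the five numbers
$$\operatorname{Re}\sum_{\xi\in B_k}\hat\theta_\xi^{(2j-1)}\,\overline{\hat\theta_\xi^{(2j)}},\qquad j=1,\dots,5,$$
and define
$$\hat v_k:=n^{-1}\sum_{\xi\in B_k}|\xi|^2D(\tilde f,\omega),\qquad\hat\mu_k:=\frac{\hat\Theta_k}{\hat\Theta_k+\hat v_k}\,I(\hat\Theta_k>2\hat v_k/\ell).$$
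With $\hat\mu_0:=1$, the estimator $\hat f$ is the function
$$1+\sum_k\hat\mu_k\sum_{\xi\in B_k}\hat\theta_\xi e^{\mathrm i\xi\cdot x}$$
truncated to the range $[\kappa,C_0]$. It does not use $s$, $Q$ or $f_0$.

**5. Oracle inequality.** Set
$$\Theta_k:=\sum_{\xi\in B_k}|\theta_\xi|^2,\qquad v_k:=n^{-1}\sum_{\xi\in B_k}|\xi|^2D(f,\omega).$$
Suppose that an oracle has unbiased estimates of the $\theta_\xi$ with variances $n^{-1}|\xi|^2D(f,\omega)$ and chooses the best weight for each block. Its risk on $B_k$ is $\Theta_kv_k/(\Theta_k+v_k)$. The estimator matches this benchmark.

THEOREM 5.1. *Let $s>s_0$ and $A>0$. Uniformly over $f\in\mathcal F$ with $|f-1|_s\le A$,*
$$E_f\|\hat f-f\|^2\le(1+o(1))\sum_{k\ge1}\frac{\Theta_kv_k}{\Theta_k+v_k}+C\ell^Cn^{-2(s+1)/(2s+q)} .$$

**6. Minimax properties of the estimator.** The remainder in Theorem 5.1 is smaller than $R_n(f)$ by a power of $n$. This leads to the main result.

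THEOREM 6.1. *For every $s>s_0$, $Q>0$ and $f_0\in\mathcal F$ with $|f_0-1|_s<\infty$,*
$$\sup_{f\in\mathcal S(s,Q,f_0,\infty)}R_n^{-1}(f)\,E_f\|\hat f-f\|^2\le1+o(1).$$

Thus one estimator attains the lower bound of Theorem 3.1 over all these classes. The two theorems also determine the ordinary minimax risk over a ball.

COROLLARY 6.1. *Let $s>s_0$, $Q>0$ and $\mathcal B:=\{f\in\mathcal F:|f-1|_s^2\le Q\}$. Then*
$$\lim_{n\to\infty}n^{\frac{2s}{2s+d+2}}\inf_{\check f}\sup_{f\in\mathcal B}E_f\|\check f-f\|^2=P(s)\sup_{f\in\mathcal B}\big(Q-|f-1|_s^2\big)^{\frac q{2s+q}}D(f)^{\frac{2s}{2s+q}} .$$
*The limit is positive and finite, and $\hat f$ attains it.*

**7. Discussion.**

7.1. *Degree of ill-posedness.* By (2.2), the problem is ill-posed of degree exactly one. Convexity of the domain plays no role. Interpolation gives
$$\|f-\tilde f\|\lesssim\|P_f-P_{\tilde f}\|_{L_2\to L_2}^{s/(s+1)}$$
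on subsets of $\mathcal F$ bounded in $H^s$. Any rate for the operator, frequentist or Bayesian, can be converted in this way on such subsets.

The derivative is gained by using enough eigenfunctions for their gradients to span $\mathbb R^d$ at each point. Using several solutions with spanning derivatives is a familiar device in hybrid inverse problems [2]. A related use of time evolution to overcome critical points appears in [12].

7.2. *Meaning of the coefficient of difficulty.* The proof of Lemma 8.1 shows that an oscillating perturbation of $f$ acts on the transition density, to first order, like a small displacement of both of its arguments. The displacement is a corrector of the kind used in homogenization. Each observation can detect its displacement through its successor and through its predecessor. This explains the matrix $J_f$, the factor $1/2$ in (2.1), and the two time directions in (4.2).

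7.3. *Sampling design.* A Markov kernel cannot increase Fisher information. Hence $J_f(x)$ is nonincreasing in $\tau$, and $D(f)$ is nondecreasing. The step affects the constant but never the rate.

7.4. *What is not covered.* The diffusion is isotropic and in divergence form, and $f$ is known near the boundary. Matrix diffusivities and unknown invariant densities are not treated. The pilot is a theoretical construction, and no claim is made about its computational cost.

**8. Proofs.** Fix a compact neighborhood $O_1\subset O$ of $\bar U$. Fix also a smooth cutoff $\zeta_0$ that is supported in the interior of $O_1$ and equals one near $\bar U$. For $f,\tilde f\in\mathcal F$ write $p:=p_f$, $h:=f-\tilde f$ and $\delta:=p-\tilde p$. Differential operators act on $x$.

*Proof of Theorem* 2.1.

Step 1: regularity. Since $s_0-1>d/2$, multiplication by $1/f$ or by $\nabla f$ is bounded on $H^r(O)$ for integers $0\le r\le s_0-1$. Write $\Delta v=(L_fv-\nabla f\cdot\nabla v)/f$. Elliptic regularity for the Neumann Laplacian then gives, for $v$ in the domain of $L_f$,
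$$\|v\|_{H^{r+2}}\lesssim\|L_fv\|_{H^r}+\|v\|_{H^{r+1}} .$$
Let $(\lambda_j,e_j)_{j\ge0}$ be the eigenpairs of $-L_f$. Iteration and the min-max principle yield
$$\|v\|_{H^{2k}}\lesssim\|(1-L_f)^kv\|\ \ (2k\le s_0+1),\qquad\|e_j\|_{H^{s_0+1}}\lesssim(1+\lambda_j)^{s_0+1},\qquad\lambda_j\gtrsim j^{2/d}.\tag{8.1}$$
Note that $H^{s_0+1}\subset C^3$. So the series $p=\sum_je^{-\tau\lambda_j}e_j(x)e_j(y)$ has uniformly bounded derivatives of order up to three in each variable.

Step 2: the upper bound in (2.2). Green's formula gives
$$m_{jk}:=\int h\,\nabla e_j\cdot\nabla\tilde e_k=(\lambda_j-\tilde\lambda_k)\langle e_j,\tilde e_k\rangle .$$
Let $F(\lambda)$ be $e^{-\tau\lambda}$ or $\lambda e^{-\tau\lambda}$, and let $F[\cdot,\cdot]$ denote its divided difference. In the basis $e_j\otimes\tilde e_k$, the kernel of $F(-L_f)-F(-L_{\tilde f})$ has coefficients $F[\lambda_j,\tilde\lambda_k]\,m_{jk}$. For $0\le\lambda\le\lambda'$,
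$$|F[\lambda,\lambda']|\lesssim e^{-\tau\lambda/2}/(1+\lambda').$$
This follows from the mean value theorem if $\lambda'\le2\lambda+2$, and from the triangle inequality otherwise.

Also, $|\int h\nabla v\cdot\nabla\tilde e_k|\lesssim\|h\|_{-1}\|\tilde e_k\|_{C^2}\|v\|_{H^2}$. By (8.1) and duality,
$$\sum_j(1+\lambda_j)^{-2}m_{jk}^2\lesssim\|h\|_{-1}^2\|\tilde e_k\|^2_{C^2}.$$
Use this for the pairs with $\tilde\lambda_k\le\lambda_j$, and the symmetric bound for the other pairs. The remaining sums converge by (8.1), and we obtain
$$\|\delta\|+\|\partial_\tau\delta\|\lesssim\|h\|_{-1}.\tag{8.2}$$

The set $\mathcal F$ is compact under $\|\cdot\|_{-1}$. By (8.2) and the bounds of Step 1, the maps $f\mapsto f$ and $f\mapsto p_f$ are continuous from $\mathcal F$ into $C^2$. The parabolic strong maximum principle and Hopf's lemma give $p_f>0$ on $\bar O^2$. Compactness then yields
$$c\le p_f\le C.\tag{8.3}$$

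Step 3: nondegeneracy. Define the vectors $z_j:=(\nabla e_j,-\lambda_je_j)\in\mathbb R^{d+1}$ and the matrix
$$H_f(x):=\sum_je^{-2\tau\lambda_j}z_j(x)z_j(x)^\top .$$
This is the Gram matrix in $L_2(dy)$ of the components of $(\nabla_xp,L_fp)$, so it is continuous in $(f,x)$.

Suppose that $(a,a_0)$ is a null vector of $H_f(x)$ at some $x\in O$. Then $a\cdot\nabla e_j(x)+a_0L_fe_j(x)=0$ for all $j$. Choose $k$ with $2k\in\{s_0,s_0+1\}$. Every $\psi\in C_c^\infty(O)$ lies in the domain of $L_f^k$, so by (8.1) its eigenfunction expansion converges in $H^{2k}\subset C^2$. Hence $a\cdot\nabla\psi(x)+a_0L_f\psi(x)=0$ for all such $\psi$, which forces $(a,a_0)=0$.

By compactness, $H_f(x)\ge cI$ on $\mathcal F\times O_1$, and likewise for any other compact subset of $O$. With (8.3), this proves the assertions about $J_f$ and $D$.

Step 4: the lower bound in (2.2). By (8.1), the series defining $H_f$ has uniformly small tails. So there is a constant $\Lambda$, independent of $\tilde f$, such that
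$$H:=\sum_{\tilde\lambda_k\le\Lambda}\tilde z_k\tilde z_k^\top\ge cI\quad\text{on }O_1 .$$
This sum has a bounded number of terms. Put $\eta:=h/\tilde f$ and
$$y_k:=(L_f+\tilde\lambda_k)\tilde e_k=\nabla\cdot(h\nabla\tilde e_k)=\tilde z_k\cdot(\tilde f\nabla\eta,\ \eta).$$
Then $(\tilde f\nabla\eta,\eta)=\zeta_0H^{-1}\sum_k\tilde z_ky_k$. The multipliers in this formula, as well as $\tilde f$ and $1/\tilde f$, are bounded in $C^2$. Therefore
$$\|h\|_{-1}\lesssim\|\eta\|_{-1}\lesssim\|\nabla\eta\|_{-2}+\|\eta\|_{-2}\lesssim\sum_k\|y_k\|_{-2}\lesssim\sum_k\|(1-L_f)^{-1}y_k\| .$$
The last step uses that $y_k$ is supported in $\bar U$. For $\lambda'\le\Lambda$ and all $\lambda\ge0$ we have $|\lambda-\lambda'|/(1+\lambda)\lesssim|e^{-\tau\lambda}-e^{-\tau\lambda'}|$. Consequently,
$$\|(1-L_f)^{-1}y_k\|^2=\sum_j\frac{(\lambda_j-\tilde\lambda_k)^2}{(1+\lambda_j)^2}\langle e_j,\tilde e_k\rangle^2\lesssim\|(P_f-P_{\tilde f})\tilde e_k\|^2 .$$
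This proves the first inequality in (2.2). The middle one compares the operator norm with the Hilbert–Schmidt norm. □

*Proof of Theorem* 3.1. We first compute the Fisher information in an oscillating direction.

Let $u$ be smooth and supported in $U$, and consider $f+tu\in\mathcal F$. By (8.2), the map $t\mapsto p_{f+tu}$ is Lipschitz in $L_2(O^2)$, and it is also pointwise continuous. So it is absolutely continuous for almost every $(x,y)$, and has an $L_2$ derivative $\dot p$ for almost every $t$. Duhamel's formula identifies the derivative at $f$:
$$\dot p=\sum_{j,k}F[\lambda_j,\lambda_k]\,m_{jk}\,e_j\otimes e_k,\qquad F(\lambda)=e^{-\tau\lambda},\quad m_{jk}=\int u\,\nabla e_j\cdot\nabla e_k .$$
A formula of this kind is also used in [8]. The scores of successive transitions are martingale differences, so the sample has Fisher information $nV^{-1}\int_{O^2}\dot p^2/p$.

LEMMA 8.1. *Fix $\chi\in C_c^\infty(U)$ and let $u(x)=\chi(x)\cos(\xi\cdot x+\pi/4)$. Then, uniformly in $f\in\mathcal F$ and $|\xi|\ge1$,*
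$$\int_{O^2}\frac{\dot p^2}p=|\xi|^{-2}\int\chi^2\,\frac{\omega^\top J_f\,\omega}{f^2}\,dx+O(|\xi|^{-3}).$$

PROOF. Distinguishing the same two cases as in Step 2 above gives
$$F[\lambda,\lambda']=-\frac{e^{-\tau\lambda'}}{1+\lambda}-\frac{e^{-\tau\lambda}}{1+\lambda'}+O\Big(\frac{e^{-\tau\min(\lambda,\lambda')/2}}{(1+\max(\lambda,\lambda'))^2}\Big).$$
Also, $|\int u\nabla v\cdot\nabla e_k|\lesssim\|u\|_{-2}\|e_k\|_{C^3}\|v\|_{H^3}$ and $\|u\|_{-2}\lesssim|\xi|^{-2}$. By (8.1),
$$\sum_j(1+\lambda_j)^{-4}m_{jk}^2\lesssim|\xi|^{-4}\|e_k\|^2_{C^3}.$$
It follows that
$$\dot p(x,y)=b(x,y)+b(y,x)+O_{L_2}(|\xi|^{-2}),\qquad b:=(1-L_f)^{-1}\nabla\cdot(u\nabla p).$$

Let $w:=\nabla u/(f|\xi|^2)$. When we apply $1-L_f$ to $b-w\cdot\nabla p$, the terms of order $|\xi|$ cancel, and
$$(1-L_f)(b-w\cdot\nabla p)=\operatorname{Re}\{e^{\mathrm i\xi\cdot x}(a_0+a_1/|\xi|)\}.$$
The amplitudes are supported in $\operatorname{supp}\chi$. The amplitude $a_0$ involves at most two derivatives of $p$ and one of $f$, so it is bounded in $H^{s_0-1}\subset H^2$. The amplitude $a_1$ involves at most one more derivative, so it is bounded in $H^{s_0-2}\subset H^1$. Both bounds are uniform in $y$.

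Pair the right-hand side with $v\in H^2$ and integrate by parts, twice for $a_0$ and once for $a_1$. The result is $O(|\xi|^{-2}\|v\|_{H^2})$. Hence, by (8.1),
$$\dot p=w(x)\cdot\nabla_xp+w(y)\cdot\nabla_yp+O_{L_2}(|\xi|^{-2}).$$
Square this, divide by $p$ and integrate. The two squares give $2\int w^\top J_fw$. The cross term is $O(|\xi|^{-3})$ by one integration by parts in $x$. Finally,
$$w=-\frac{\chi\sin(\xi\cdot x+\pi/4)}{f|\xi|}\,\omega+O(|\xi|^{-2}),$$
and $\sin^2$ may be replaced by $1/2$ at a further cost of $O(|\xi|^{-3})$. □

Define the cutoff $K=K(f)$ by
$$K^{2s+q}=\frac{nQ(s+q)(2s+q)}{sD(f)} .$$
Direct integration shows that
$$Q=\frac{D(f)K^{2s+q}}n\int_0^1r^{q-1}(r^s-r^{2s})\,dr\tag{8.4}$$
and
$$R_n(f)=\frac{D(f)K^q}n\int_0^1r^{q-1}(1-r^s)\,dr=QK^{-2s}+\frac{D(f)K^q}n\int_0^1r^{q-1}(1-r^s)^2\,dr .\tag{8.5}$$

For the rest of this proof take $K=K(f_0)$ and fix a small $\varepsilon>0$. Choose finitely many disjoint cubes $\mathcal C\subset U$ with a common side $a$ and centers $x_{\mathcal C}$, and put
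$$\sigma_{\mathcal C}^2(\omega):=\frac{Vf_0^2(x_{\mathcal C})}{2\,\omega^\top J_{f_0}(x_{\mathcal C})\,\omega}.$$
By continuity, the cubes can be chosen so that two conditions hold for all $\omega$:

- the sum $\sum_{\mathcal C}a^d\sigma^2_{\mathcal C}(\omega)$ is within a factor $1\pm\varepsilon$ of $D(f_0,\omega)$;
- on each cube, $\omega^\top J_{f_0}\omega/f_0^2$ varies by a factor of at most $1+\varepsilon$.

Take $\chi_{\mathcal C}\in C_c^\infty(\mathcal C)$ with values in $[0,1]$ and with mean at least $1-\varepsilon/2$ over $\mathcal C$.

Let $\alpha=(\mathcal C,\xi)$ run over the cubes and over $\xi\in(2\pi/a)\mathbb Z^d$ with $\varepsilon K\le|\xi|<K$. The functions
$$\varphi_\alpha:=(2/a^d)^{1/2}\cos(\xi\cdot x+\pi/4)\,I(x\in\mathcal C)$$
are orthonormal. Set
$$u_\alpha:=\chi_{\mathcal C}\varphi_\alpha,\qquad\sigma_\alpha^2:=n^{-1}|\xi|^2\sigma^2_{\mathcal C}(\omega),\qquad t_\alpha^2:=\sigma_\alpha^2\big[(K/|\xi|)^s-1\big].$$
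Let $Y_\alpha$ be independent with a common symmetric, compactly supported $C^1$ density that has variance at most one and Fisher information at most $1+\varepsilon$. The prior is
$$f=f_0+g,\qquad g:=(1-2\varepsilon)\sum_\alpha t_\alpha Y_\alpha u_\alpha .$$

We check that this prior lives essentially on the class. Bernstein's inequality on each cube gives $\|\sum c_\alpha u_\alpha\|_\sigma\lesssim K^\sigma(\sum c_\alpha^2)^{1/2}$ for each $\sigma\ge0$. There are $O(K^d)$ indices, and $t_\alpha^2\lesssim K^2/n\asymp K^{-2s-d}$. Thus, on the whole support of the prior,
$$\|g\|\lesssim K^{-s},\qquad\|g\|_\infty\lesssim\|g\|_{s_0}\lesssim K^{s_0-s}.$$
For large $n$ it follows that $f\in\mathcal F$, $\|g\|_\infty\le\rho_n$, and $R_n(f)=R_n(f_0)(1+o(1))$.

Next, $|u_\alpha|_s^2\le|\xi|^{2s}(1+o(1))$, because the $\chi_{\mathcal C}$ are fixed and smooth. Riemann sums and (8.4) give $E|g|_s^2\le(1-\varepsilon)Q$ for large $n$. The variable $|g|_s^2$ is a quadratic form in the $Y_\alpha$. Its matrix is nonnegative definite, with bounded trace and with operator norm $O(K^{-d})$. Hence its variance is $O(K^{-d})$, and the prior probability of $|g|_s^2>Q$ tends to zero.

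We use the van Trees inequality [7] in the following form. Let a scalar parameter have an absolutely continuous prior density that vanishes at the ends of its support and has Fisher information $I_0$. Let the likelihood be absolutely continuous in the parameter, with mean-zero score and Fisher information at most $I_1$. Then the Bayes risk for an affine function of slope $\gamma$ is at least $\gamma^2/(I_0+I_1)$.

Apply this to the coefficient of $u_\alpha$, conditionally on the other coefficients, and to the functional $\langle g,\varphi_\alpha\rangle$. The slope is $\langle u_\alpha,\varphi_\alpha\rangle\ge1-\varepsilon$ for large $n$. By Lemma 8.1 and the continuity of $J_f$, we may take $I_1=(1+2\varepsilon)\sigma_\alpha^{-2}$. Summing over $\alpha$, we find that the Bayes risk for the vector $(\langle g,\varphi_\alpha\rangle)_\alpha$ is at least
$$(1-C\varepsilon)\sum_\alpha\frac{\sigma_\alpha^2t_\alpha^2}{\sigma_\alpha^2+t_\alpha^2}=(1-C\varepsilon)\sum_\alpha\sigma_\alpha^2\big[1-(|\xi|/K)^s\big]\ge(1-C'\varepsilon)R_n(f_0).$$
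The last step uses (8.5), and $C$, $C'$ do not depend on $\varepsilon$.

By Bessel's inequality, $\|\check f-f\|^2$ dominates the loss of the estimate $(\langle\check f-f_0,\varphi_\alpha\rangle)_\alpha$. Project this estimate onto a ball of radius $O(K^{-s})$ that contains all possible values of the vector. The loss does not increase and is now $O(R_n(f_0))$. So the event $|g|_s^2>Q$ contributes $o(R_n(f_0))$ to the Bayes risk. Letting $\varepsilon\to0$ finishes the proof. □

*Proof of Theorem* 5.1. By (8.3), the chain is uniformly geometrically ergodic. The joint law of the twelve segments is therefore within $O(n^{-1})$, in total variation, of the law of independent stationary segments. The loss is bounded, so we may treat the segments as independent. Ergodicity also gives
$$\operatorname{Var}\sum_{l=1}^N\Psi(Z_{l-1},Z_l)\lesssim N\|\Psi\|^2.\tag{8.6}$$

LEMMA 8.2. *The pilot satisfies $E\|f-\tilde f\|_{-1}^2\lesssim\ell^2n^{-2(s+1)/(2s+q)}$.*

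PROOF. We follow the argument of [3]. Let $\mathcal L_T$ be the log-likelihood ratio of $f_T$ to $f$ on the pilot segment. Let $\mathcal A$ be the operator with kernel $\sqrt{p\,p_{f_T}}$. Then $\mathcal A1(x)=1-\mathcal H^2(x)$, where $\mathcal H(x)$ is the Hellinger distance between the two transition laws from $x$. By (8.3),
$$\mathcal A^21\le1-c\int\mathcal H^2\le1-c'\|p-p_{f_T}\|^2 .$$
Hence $Ee^{\mathcal L_T/2}\le\exp(-cm\|p-p_{f_T}\|^2)$. Since $\sum_Te^{-w_T}\le1$, the selected polynomial $\tilde T$ satisfies
$$E\exp\{\mathcal L_{\tilde T}/2-w_{\tilde T}+cm\|p-\tilde p\|^2\}\le1 .$$
Jensen's inequality and the definition of $\tilde T$ now give, for every $T$,
$$cm\,E\|p-\tilde p\|^2\le-E\mathcal L_T/2+w_T\lesssim m\|p-p_{f_T}\|^2+w_T .$$
Take $u=\lceil n^{1/(2s+q)}\rceil$, and let $T\in\mathcal T_u$ be the rounded partial Fourier sum of $\theta$. Then $\|f-f_T\|_{-1}\le2\|\theta-T\|_{-1}\lesssim u^{-s-1}$ and $w_T\lesssim u^d\ell$. Both sides of (2.2) complete the proof. □

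From now on we condition on the pilot. The following observation handles coefficients that depend on both position and direction.

Let $a(x,\omega)$ be supported in $x\in O_1$ and smooth in $\omega$ near the unit sphere, with all $\omega$-derivatives bounded. Cut it off in $\omega$ and expand it in a Fourier series in $\omega$ on $[-2,2]^d$. This writes $a$ as a rapidly convergent sum of products of a function of $x$ and a bounded function of $\omega$. Parseval's identity, applied to each product, yields
$$\sum_{\xi\ne0}|\xi|^{-2\sigma}\Big|\int v(x)a(x,\omega)e^{-\mathrm i\xi\cdot x}dx\Big|^2\lesssim\|v\|_{-\sigma}^2\tag{8.7}$$
for $\sigma=0$. It also yields (8.7) for $\sigma=1$, provided that $a$ and its $\omega$-derivatives are bounded in $C^1$ as functions of $x$.

LEMMA 8.3. *The biases $\beta_\xi:=E\hat\theta_\xi-\theta_\xi$ are the same for all segments, and $\sum_\xi|\beta_\xi|^2\lesssim\|h\|_{-1}^2$.*

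PROOF. We have $\beta_0=-h_0$. For $\xi\ne0$, stationarity and symmetry give $\beta_\xi=\int_{O^2}\delta\,\Gamma_\xi-h_\xi$. Subtracting the two Kolmogorov equations gives
$$L_{\tilde f}\delta=\partial_\tau\delta-\nabla\cdot(h\nabla p).\tag{8.8}$$
Since $G_\xi$ has compact support in $x$, integration by parts shows that
$$\int_{O^2}\delta\,\Gamma_\xi=\int_{O^2}h\,\nabla\tilde p\cdot\nabla G_\xi+\int_{O^2}h\,\nabla\delta\cdot\nabla G_\xi+\int_{O^2}\partial_\tau\delta\;G_\xi .\tag{8.9}$$

Consider the first term. Recall that $\int\nabla\tilde p\,\tilde S^\top dy=\tilde J$ and that $\zeta=1$ near $\bar U$. On $\bar U$ we therefore have
$$\int\nabla\tilde p\cdot\nabla G_\xi\,dy=e^{-\mathrm i\xi\cdot x}\big[1+a(x,\omega)/|\xi|\big].$$
The function $a$ is built from $\tilde J$, $\nabla\tilde J$ and $\int\sum_j\partial_j\tilde p\,\partial_j\tilde S\,dy$, so it is bounded in $C^1$. Apply (8.7) with $\sigma=1$ to $\zeta_0a$. The first term of (8.9) thus equals $h_\xi$ plus a sequence whose $l_2$ norm is $O(\|h\|_{-1})$.

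In the other two terms, integrate over $y$ first and apply (8.7) with $\sigma=0$. Their $l_2$ norms are $O(\|h\|_\infty\|\nabla\delta\|)$ and $O(\|\partial_\tau\delta\|)$. The latter is $O(\|h\|_{-1})$ by (8.2). Multiplying (8.8) by $\delta$, integrating and using (8.2) gives $\|\nabla\delta\|\lesssim\|h\|$. Finally, interpolation between $H^{-1}$ and $H^{s_0}$ gives
$$\|h\|_\infty\|h\|\lesssim\|h\|_{s_0-2}\|h\|\lesssim\|h\|_{-1}^{(s_0+2)/(s_0+1)}\lesssim\|h\|_{-1}.\qquad\square$$

LEMMA 8.4. (a) *For $\xi\ne0$, $\operatorname{Var}\hat\theta_\xi\lesssim(|\xi|^2+\ell^4)/n$.*

(b) *For $k\ge1$ and any auxiliary segment, $\operatorname{Var}\sum_{\xi\in B_k}c_\xi\hat\theta^{(j)}_\xi\lesssim r_k^2m^{-1}\sum|c_\xi|^2$.*

(c) *Uniformly over $|\xi|\ge\ell^3$ and $\|h\|_{-1}\le1/\ell$,*
$$\operatorname{Var}\hat\theta_\xi=n^{-1}|\xi|^2D(f,\omega)(1+o(1)).$$

PROOF. Differentiation in (4.1) gives
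$$\Gamma_\xi=-\mathrm i|\xi|e^{-\mathrm i\xi\cdot x}\gamma(x,y)+O(\ell^2),\qquad\gamma:=\zeta\tilde f\,\frac{\omega\cdot\tilde S}{\omega^\top\tilde J\omega}.\tag{8.10}$$
Together with (8.6), this proves (a).

More precisely, $\Gamma_\xi$ is a finite sum of terms $|\xi|^je^{-\mathrm i\xi\cdot x}a(x,\omega)b(x,y)$, with $j\in\{1,0,-1\}$, $a$ as in (8.7), and $|b|\lesssim\ell^{1-j}$. The dual form of (8.7) then gives $\|\sum_{B_k}c_\xi\Gamma_\xi\|^2\lesssim r_k^2\sum|c_\xi|^2$. With (8.6), this proves (b).

For (c), note that $\int\gamma\tilde p\,dy=0$ and $\|\delta\|_\infty=o(1)$. Hence $\gamma^\circ:=\gamma-\int\gamma p\,dy$ differs from $\gamma$ by $o(1)$, uniformly. By (8.6), replacing $\gamma$ with $\gamma^\circ$ and dropping the remainder in (8.10) changes the standard deviation of $\hat\theta_\xi$ by $o(|\xi|n^{-1/2})$. Apart from two end terms, what remains of the sum in (4.2) is $-\mathrm i|\xi|\sum_l(A_l^++A_l^-)$, where
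$$A_l^\pm:=e^{-\mathrm i\xi\cdot Z_l}\gamma^\circ(Z_l,Z_{l\pm1}).$$

The variable $A_l^+$ is centered given $(Z_j)_{j\le l}$. By reversibility, $A_l^-$ is centered given $(Z_j)_{j\ge l}$. So the only possibly nonzero covariances between distinct terms are those of $A_l^+$ with $A_{l+j}^-$, $j\ge1$.

For $j=1$, integration by parts in the variable $Z_l$ bounds this covariance by $O(\ell/|\xi|)$. For $j\ge2$, the same integration by parts gives $|E(A_l^+\mid Z_{l+1})|\lesssim\ell/|\xi|$. By geometric ergodicity, the sum of the covariances over $j$ is then $O(\ell/|\xi|)=o(1)$. Finally,
$$E|A_l^\pm|^2=V^{-1}\int\zeta^2\frac{\tilde f^2}{\omega^\top\tilde J\omega}\,dx+o(1)=2V^{-2}D(f,\omega)+o(1).$$
There are $2N(1+o(1))$ such terms, and the normalizing factor is $|\xi|^2V^2/(4N^2)$. Since $N=n(1+o(1))$, part (c) follows. □

We return to the theorem. By Lemma 8.2 and Markov's inequality, the event $\|h\|_{-1}>1/\ell$ contributes no more than the stated remainder. We work on its complement, where $\hat v_k=v_k(1+o(1))$ uniformly in $k$.

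Put $\theta'_\xi:=\theta_\xi+\beta_\xi$ and $t:=1/\ell$. Fix $k\ge1$, drop that index, and set $\Theta':=\sum_B|\theta'_\xi|^2$ and $M:=\#B$. Then $M\gtrsim r^d/\ell$ and $\hat v\asymp Mr^2/n$. The weight $\hat\mu$ is independent of the main segment. So, by Lemma 8.4(c), the conditional risk for estimating $\theta'$ on $B$ is at most $(1+o(1))\varrho(\hat\mu)$, where
$$\varrho(\mu):=(1-\mu)^2\Theta'+\mu^2\hat v=\varrho_*+(\Theta'+\hat v)(\mu-\mu_*)^2,\qquad\mu_*:=\frac{\Theta'}{\Theta'+\hat v},\quad\varrho_*:=\mu_*\hat v .$$

Each of the five cross products defining $\hat\Theta$ has mean $\Theta'$. By Lemma 8.4(b), its variance is at most
$$C\big[\Theta'r^2/m+Mr^4/m^2\big]\lesssim\ell^2\hat v(\Theta'+\hat v)/M .$$
The median can miss an interval only if at least three of the five numbers miss it. Chebyshev's inequality therefore gives
$$\Pr\{|\hat\Theta-\Theta'|>t(\Theta'+\hat v)\}\lesssim\frac{\ell^{12}}{M^3}\cdot\frac{\hat v}{\Theta'+\hat v}.$$
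Since $\varrho(\hat\mu)\le\Theta'+\hat v$, this event contributes $O(\ell^{12}\hat v/M^3)=O(\ell^{14}/n)$.

Outside this event there are two cases.

- If $\hat\Theta\le2t\hat v$, then $\Theta'\le6t\hat v$, and $\varrho(0)=\Theta'\le(1+6t)\varrho_*$.
- If $\hat\Theta>2t\hat v$, then $\Theta'\ge t\hat v/2$ and $|\hat\mu-\mu_*|\le2t\hat v/(\Theta'+\hat v)$. Hence $\varrho(\hat\mu)\le(1+8t)\varrho_*$.

There are $O(\ell^2)$ blocks. By Lemma 8.4(a), the block $B_0$ contributes $O(\ell^C/n)$. The omitted frequencies contribute $O(n^{-2s_0})$. Truncation to $[\kappa,C_0]$ does not increase the error.

It remains to pass from $\theta'$ to $\theta$, both in the loss and in $\varrho_*=\min_\mu\varrho(\mu)$. For this use $|x+y|^2\le(1+t)|x|^2+(1+\ell)|y|^2$. The cost is a factor $1+o(1)$ and an additive term $C\ell\sum|\beta_\xi|^2$. Lemmas 8.2 and 8.3 bound the expectation of that term by the stated remainder. □

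*Proof of Theorem* 6.1. The class is bounded in $H^s$, so Theorem 5.1 applies, and its remainder is $o(R_n(f))$. Let $K=K(f)$. Put $\mu_k:=1$ if $r_k<K/\ell$, and $\mu_k:=(1-(r_k/K)^s)_+$ otherwise. The oracle's risk is at most
$$\sum_k(1-\mu_k)^2\Theta_k+\sum_k\mu_k^2v_k .$$
The first sum does not exceed
$$K^{-2s}\sum_{|\xi|\ge K/\ell}|\xi|^{2s}|\theta_\xi|^2\le K^{-2s}\big(\sqrt Q+o(1)\big)^2,$$
because the tail of the convergent series $|f_0-1|_s^2$ tends to zero. The second is a Riemann sum, equal to
$$(1+o(1))\,\frac{D(f)K^q}n\int_0^1r^{q-1}(1-r^s)^2\,dr .$$
This holds uniformly in $f$ by the continuity of $D(f,\omega)$. By (8.5), the total is at most $R_n(f)(1+o(1))$. □

*Proof of Corollary* 6.1. For the upper bound, take any sequence $f_n\in\mathcal B$. Along a subsequence it converges to some $f_0\in\mathcal B$, weakly in $H^s$ and strongly in $H^{-1}$. Then $D(f_n)\to D(f_0)$, and
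$$|f_n-f_0|_s^2=|f_n-1|_s^2-|f_0-1|_s^2+o(1).$$
Apply Theorem 6.1 with radius $Q-|f_0-1|_s^2+\varepsilon$, and let $\varepsilon\to0$.

For the lower bound, take an interior $f_0\in\mathcal B$ and $0<Q'<Q-|f_0-1|_s^2$. Over $\mathcal S(s,Q',f_0,1/\ell)$, the difference $f-f_0$ is bounded in $H^s$ and tends to zero in $L_2$. Its $H^s$ inner product with $f_0-1$ therefore tends to zero uniformly. Hence this class is contained in $\mathcal B$ for large $n$, and Theorem 3.1 applies.

Let $Q'$ increase to $Q-|f_0-1|_s^2$. For an arbitrary $f\in\mathcal B$, use the interior pivots $f_0=1+t(f-1)$ with $t\uparrow1$, together with the continuity of $D$. The supremum is finite because $D$ is bounded, and it is positive because $1\in\mathcal B$. □

## REFERENCES

[1] Alberti, G. S., Barnes, D., Jambhale, A. and Nickl, R. (2025). On low frequency inference for diffusions without the hot spots conjecture. *Math. Stat. Learn.*

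[2] Bal, G. and Uhlmann, G. (2013). Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions. *Comm. Pure Appl. Math.* **66**.

[3] Barron, A. R. and Cover, T. M. (1991). Minimum complexity density estimation. *IEEE Trans. Inform. Theory* **37**.

[4] Cavalier, L. and Tsybakov, A. (2002). Sharp adaptation for inverse problems with random noise. *Probab. Theory Related Fields* **123**.

[5] Efromovich, S. (2007). Conditional density estimation in a regression setting. *Ann. Statist.* **35**.

[6] Efromovich, S. and Pinsker, M. S. (1984). A learning algorithm for nonparametric filtering. *Autom. Remote Control* **45**.

[7] Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* **1**.

[8] Giordano, M. and Wang, S. (2025). Statistical algorithms for low-frequency diffusion data: a PDE approach. *Ann. Statist.* **53**.

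[9] Gobet, E., Hoffmann, M. and Reiß, M. (2004). Nonparametric estimation of scalar diffusions based on low frequency data. *Ann. Statist.* **32**.

[10] Golubev, G. K. (1991). LAN in problems of nonparametric estimation of functions and lower bounds for quadratic risks. *Theory Probab. Appl.* **36**.

[11] Hansen, L. P., Scheinkman, J. A. and Touzi, N. (1998). Spectral methods for identifying scalar diffusions. *J. Econometrics* **86**.

[12] Jambhale, A. (2026). Posterior consistency under dependent errors in non-linear inverse problems with applications to time evolution equations. arXiv:2610.07240.

[13] Nickl, R. (2024). Consistent inference for diffusions from low frequency measurements. *Ann. Statist.* **52**.

[14] Nickl, R. and Söhl, J. (2017). Nonparametric Bayesian posterior contraction rates for discretely observed scalar diffusions. *Ann. Statist.* **45**.

[15] Pinsker, M. S. (1980). Optimal filtering of square-integrable signals in Gaussian noise. *Probl. Inf. Transm.* **16**.
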